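\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\frH}{\mathfrak H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\Hc}{{\dot H^{1/2}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ux}{\underline x}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\parskip=6pt

\title[GP hierarchy at critical regularity]
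{Unconditional uniqueness for the cubic Gross-Pitaevskii hierarchy at critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditional uniqueness in $L^\infty_t\frH^{1/2}$ for the focusing and the
defocusing cubic Gross-Pitaevskii hierarchy in $\R^3$. The exponent $1/2$ is scaling
critical, and is the smallest one for which the interaction term is defined. No smallness,
norm continuity or frequency localization is assumed. The main step is to show that the
$\Hc$ norm of a solution to the cubic NLS is unbounded near a finite blowup time,
without assuming radial symmetry or finite energy.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we extend the unconditional uniqueness theorem for the cubic
Gross-Pitaevskii (GP) hierarchy in $\R^3$ to the endpoint of the Sobolev scale.
The hierarchy governs the marginal density matrices of a Bose gas with delta interactions,
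in the limit of infinitely many particles. It reads
\begin{equation}\label{eq-GP}
 i\partial_t\gamma^{(k)}=\sum_{j=1}^k[-\Delta_{x_j},\gamma^{(k)}]
 +\lambda B_{k+1}\gamma^{(k+1)},\qquad k\in\N,
\end{equation}
where $\gamma^{(k)}(t)$ acts on $L^2_{sym}(\R^{3k})$ and, with $\ux_k=(x_1,\dots,x_k)$,
\[
 (B_{k+1}\gamma^{(k+1)})(\ux_k;\ux_k')=\sum_{j=1}^k
 \Big(\gamma^{(k+1)}(\ux_k,x_j;\ux_k',x_j)-\gamma^{(k+1)}(\ux_k,x_j';\ux_k',x_j')\Big).
\]
The sign $\lambda=1$ is called defocusing, and $\lambda=-1$ focusing.

Let $S^{(k,s)}=\prod_{j=1}^k(1-\Delta_{x_j})^{s/2}(1-\Delta_{x_j'})^{s/2}$. The space
$\frH^s$ consists of the sequences with $\tr|S^{(k,s)}\gamma^{(k)}|\le M^{2k}$ for some
$M<\infty$ and all $k$. A \emph{mild solution} in $L^\infty_{t\in[0,T)}\frH^s$ obeys this
bound with $M$ independent of $t$, and satisfies
\begin{equation}\label{eq-mild}
 \gamma^{(k)}(t)=U^{(k)}(t)\gamma^{(k)}(0)
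 -i\lambda\int_0^tU^{(k)}(t-t')B_{k+1}\gamma^{(k+1)}(t')\,dt'
\end{equation}
as an identity of tempered distributions, for every $k$ and $t\in[0,T)$. Here
$U^{(k)}(t)=\prod_je^{it(\Delta_{x_j}-\Delta_{x_j'})}$.
Factorized solutions $(|u\rangle\langle u|)^{\otimes k}$ arise from the cubic nonlinear
Schr\"odinger equation (NLS)
\begin{equation}\label{eq-NLS}
 i\partial_tu+\Delta u=F(u),\qquad F(u)=\lambda|u|^2u,
\end{equation}
with energy $E(u)=\frac12\|\nabla u\|_2^2+\frac\lambda4\|u\|_4^4$. The scaling
$u\mapsto Nu(N^2t,Nx)$ preserves both \eqref{eq-NLS} and the $\Hc$ norm.

Erd\H os, Schlein and Yau \cite{ESY1,ESY2} proved uniqueness in $L^\infty_t\frH^1$ as part of
their derivation of the NLS from many-body dynamics. Klainerman and Machedon \cite{KM} found
a short proof under an additional space-time bound. Chen, Hainzl, Pavlovi\'c and Seiringer
\cite{CHPS} introduced the quantum de Finetti theorem into this problem. They reproved
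unconditional uniqueness in $L^\infty_t\frH^1$, for both signs, and represented the solution
as a mixture of NLS trajectories. Hong, Taliaferro and Xie \cite{HTX} lowered the regularity
to $s>\frac12$. Ammari, Liard and Rouffort \cite{ALR} showed in general that uniqueness for a
hierarchy follows from uniqueness of bounded weak solutions to the underlying equation.

At critical regularity, bounded solutions need not be continuous in norm a priori, and
short time intervals no longer provide a small parameter. For energy-critical and
energy-supercritical hierarchies, uniqueness was proved in \cite{CH,CSZ} assuming that the
high frequencies are uniformly small. X.~Chen, Holmer and Shen \cite{CHS} recently removed this
assumption for the defocusing energy-critical quintic hierarchy, where the conserved energy
controls the critical norm. No such conservation law is available for \eqref{eq-NLS}.
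Luo and Zheng \cite{LZ} recently proved uniqueness for \eqref{eq-NLS} in the class $C_t\Hc$
of norm continuous solutions. The hierarchy, however, requires the class $L^\infty_tH^{1/2}$.

Passing from $C_t$ to $L^\infty_t$ involves a question about singularities. A solution that
blows up with bounded $H^{1/2}$ norm would, after time reversal, violate uniqueness.
Kenig and Merle \cite{KeM} excluded such solutions in the defocusing case. In the focusing
case, Merle and Rapha\"el \cite{MR} excluded them for radial data of finite energy, and
even obtained a logarithmic lower bound on the $L^3$ norm. To our knowledge, the focusing
problem has remained open when either of these two assumptions is dropped. We solve it here
with neither assumption, and deduce uniqueness for \eqref{eq-GP} in $L^\infty_t\frH^{1/2}$.

\section{Statement of main results}

\subsection{Prerequisites}

We consider the same hierarchies as \cite{CHPS,HTX}, namely those covered by the
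following theorem.

\begin{theorem}[Quantum de Finetti, \cite{HM,St,AN,LNR}]\label{thm-dF}
Let $\gamma^{(k)}\ge0$ be trace class operators on $L^2_{sym}(\R^{3k})$, $k\in\N$. Suppose
that they are admissible, meaning $\tr\gamma^{(k)}=1$ and
$\gamma^{(k)}=\tr_{k+1}\gamma^{(k+1)}$, or that they are the weak-* limits of the marginals
of bosonic $N$-particle states as $N\to\infty$. Then there is a unique phase invariant Borel
probability measure $\mu$ on the closed unit ball of $L^2(\R^3)$ such that
\[
 \gamma^{(k)}=\int(|\phi\rangle\langle\phi|)^{\otimes k}\,d\mu(\phi),\qquad k\in\N.
\]
\end{theorem}

We call such sequences \emph{of de Finetti type}. For them,
$\tr|S^{(k,1/2)}\gamma^{(k)}|=\int\|\phi\|_{H^{1/2}}^{2k}d\mu$. By Chebyshev's inequality,
the bound defining $\frH^{1/2}$ says that $\mu$ is carried by
$\cB_M=\{\|\phi\|_{H^{1/2}}\le M\}$. The interaction term has the kernel
\begin{equation}\label{eq-B}
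 \int\sum_{j=1}^k\big(|\phi(x_j)|^2-|\phi(x_j')|^2\big)
 \prod_{i=1}^k\phi(x_i)\overline{\phi(x_i')}\,d\mu(\phi),
\end{equation}
which is a tempered distribution because $\Hc\subset L^3$.

We also use the standard local theory of \eqref{eq-NLS}, which holds for both signs; see
\cite{CW,Ka}, \cite[Section 2]{KeM} and \cite{KT}. Let $\cH=\Hc\cap\dot H^1$.
\begin{itemize}
\item[(S1)] Each $\phi\in\Hc$ has a unique maximal \emph{strong solution} $u(t)=S_t\phi$,
$T_-(\phi)<t<T_+(\phi)$, with $u\in C_t\Hc$ and $|\nabla|^{1/2}u\in L^2_{t,loc}L^6_x$.
The map $(t,\phi)\mapsto S_t\phi$ is continuous and has an open domain. If $T_+<\infty$, then
$u\notin L^5([0,T_+)\times\R^3)$. If $\phi$ is small, then $u$ is global and
$\|u(t)\|_\Hc\le2\|\phi\|_\Hc$.
\item[(S2)] Let $w_n$ be bounded in $C([0,T];\Hc)\cap L^5([0,T]\times\R^3)$, and let
$|\nabla|^{1/2}(i\partial_tw_n+\Delta w_n-F(w_n))\to0$ in $L^2_tL^{6/5}_x$. Then
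$S_tw_n(0)$ exists on $[0,T]$ for large $n$, and $S_tw_n(0)-w_n(t)\to0$ in $C([0,T];\Hc)$.
\item[(S3)] If $\phi\in H^{1/2}$, then $u\in C_tH^{1/2}\cap L^2_{t,loc}L^6_x$ and the mass is
conserved. If $\phi\in\cH$, then $u\in C_t\cH$, and energy and momentum are conserved. In the
latter case $u$ exists for $|t|\le c_0\|\nabla\phi\|_2^{-4}$, and its $\Hc$ and $\dot H^1$
norms at most double during this time.
\item[(S4)] A weakly continuous distributional solution in $L^\infty_t\cH$ is strong.
\end{itemize}
For (S4), note that the difference $w$ of two such solutions with equal data lies in
$L^\infty(J;L^2)$ on a short interval $J$, and that
$\|w\|_{L^\infty L^2}\le C|J|^{1/2}\|w\|_{L^\infty L^2}$ by the Strichartz estimate.
Finally, the theorems of Arzel\`a-Ascoli and Rellich give the following.
\begin{itemize}
\item[(S5)] A sequence of strong solutions that is bounded in $L^\infty_t\Hc$ and locally
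bounded in $L^4_{t,x}$ has a subsequence that converges weakly in $\Hc$, locally uniformly in
$t$, to a weakly continuous distributional solution.
\end{itemize}

\subsection{Main results}

Throughout, $\lambda\in\{1,-1\}$.

\begin{theorem}\label{thm-main}
Let $(\gamma^{(k)}(t))_{k\in\N}$ be a mild solution of \eqref{eq-GP} in
$L^\infty_{t\in[0,T)}\frH^{1/2}$ that is of de Finetti type at each $t$. Then it is the only
such solution with its initial data. If $\mu$ is the de Finetti measure of these data, then
$T_+(\phi)\ge T$ for $\mu$-almost every $\phi$, and
\[
 \gamma^{(k)}(t)=\int(|S_t\phi\rangle\langle S_t\phi|)^{\otimes k}\,d\mu(\phi),
 \qquad k\in\N,\quad t\in[0,T).
\]
\end{theorem}

Uniqueness therefore holds in $L^\infty_t\frH^s$ for all $s\ge\frac12$. This is the whole
range in which \eqref{eq-B} is defined: the function $\phi=|x|^{-1}e^{-|x|^2}$ belongs to
$H^s$ for every $s<\frac12$, but $|\phi|^2\phi$ is not locally integrable.

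A \emph{weak solution} of \eqref{eq-NLS} on an interval $I$ is a bounded, weakly continuous
map $u:I\to H^{1/2}$ that satisfies the Duhamel formula in $H^{-2}$.

\begin{theorem}\label{thm-weak}
Every weak solution of \eqref{eq-NLS} is strong. In particular, it is determined by its value
at any one time.
\end{theorem}

\begin{theorem}\label{thm-blowup}
If $\phi\in H^{1/2}(\R^3)$ and $T_+(\phi)<\infty$, then
\[
 \limsup_{t\uparrow T_+(\phi)}\|S_t\phi\|_\Hc=\infty .
\]
\end{theorem}

For $\lambda=1$, Theorem \ref{thm-blowup} is due to Kenig and Merle \cite{KeM}. Our proof
treats both signs.

In Sections \ref{sec-hier}--\ref{sec-weak} we reduce Theorems \ref{thm-main} and
\ref{thm-weak} to Theorem \ref{thm-blowup}. For the latter we follow the strategy proposed in
\cite[Section 1.2]{MR}, which is to extract a solution of nonpositive energy from the
singularity and to exclude it by a Liouville theorem. The nonradial Liouville theorem is
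proved in Section \ref{sec-liouville}.

The extraction is the harder part, because $\phi$ may have infinite energy. In Sections
\ref{sec-rec} and \ref{sec-energy} we show that the energy below frequency $K$ is almost
conserved up to time $e^{cK}$, as long as the solution does not concentrate above frequency
$1$. After rescaling by $2^n$, the lifespan is of order $4^n$, so we may take $K\sim n$.
The divergence of $\sum1/n$ then provides scales at which the truncated initial energy tends
to zero. This last step is carried out in Section \ref{sec-end}.

\section{Proof of Theorem \ref{thm-main}}\label{sec-hier}

We assume Theorem \ref{thm-weak}. The reduction is that of Ammari, Liard and Rouffort
\cite{ALR}, and we include it for completeness. We use the superposition principle of
Ambrosio and Trevisan \cite[Theorem 7.1]{AT}, which states the following.

Let $(\widetilde\mu_t)_{t\in[0,T']}$ be a weakly continuous family of probability measures on
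$\R^\infty$, and let $b$ be a Borel vector field whose components are integrable with respect
to $d\widetilde\mu_tdt$. Suppose that
\begin{equation}\label{eq-cont}
 \int\Psi\,d\widetilde\mu_t-\int\Psi\,d\widetilde\mu_0
 =\int_0^t\!\!\int b(s,\cdot)\cdot\nabla\Psi\,d\widetilde\mu_s\,ds
\end{equation}
for all $C^1_b$ functions $\Psi$ of finitely many coordinates. Then the $\widetilde\mu_t$ are
the time marginals of a probability measure on continuous paths, almost all of which solve
$w(t)=w(0)+\int_0^tb(s,w(s))ds$ in each coordinate.

Fix $T'<T$. Let $\mu_t$ be the de Finetti measure at time $t$, and put
\[
 \widetilde\mu_t=(e^{-it\Delta})_\#\mu_t,\qquad b(t,\phi)=-ie^{-it\Delta}F(e^{it\Delta}\phi).
\]
The real and imaginary parts of the Hermite coefficients $z_n(\phi)$ identify $\cB_M$, in
its weak topology, with a compact subset of $\R^\infty$. On this set, each component of $b$
is bounded and Borel.

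Apply $U^{(k)}(-t)$ to \eqref{eq-mild} and test against a tensor product of Hermite
functions. By \eqref{eq-B}, this gives \eqref{eq-cont} for each monomial $\Psi$ of equal
degrees in $z$ and $\bar z$. For all other monomials, both sides vanish by phase invariance.
Polynomials are $C^1$ dense on compact sets. Hence \eqref{eq-cont} holds in general, and it
also shows that $\widetilde\mu_t$ is weakly continuous.

Almost every path $w$ of the resulting measure lies in $\cB_M$ at all rational times, and so
at all times. Thus $e^{it\Delta}w(t)$ is a weak solution on $[0,T']$. By Theorem
\ref{thm-weak}, it equals $S_tw(0)$. Consequently $T_+>T'$ holds $\mu$-almost everywhere, and
$\mu_t=(S_t)_\#\mu$ for $t\le T'$. \qed

\section{Bounds on the Duhamel operator}\label{sec-lin}

\subsection{Notation}

Let $\kappa=1.1$. Fix a smooth even function $0\le q\le1$ that equals $1$ on $[-1,1]$ and is
supported in $[-\kappa,\kappa]$. With $\xi$ and $\sigma$ dual to $x$ and $t$, let $P_{\le N}$
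have the symbol $q(|\xi|^2/N^2)$, and let $Q_{\le\omega}$ have the symbol
$q(\sigma/\omega)^2$. Thus
\begin{equation}\label{eq-QP}
 Q_{\le K^2}e^{it\Delta}\phi=e^{it\Delta}P_{\le K}^2\phi .
\end{equation}
We put $P_{>N}=1-P_{\le N}$, $Q_{>\omega}=1-Q_{\le\omega}$ and $P_N=P_{\le N}-P_{\le N/2}$.
Sums over $N$ and $\tau$ are dyadic. We write $[a]=\min(a,1/a)$, and $\delta>0$ is an absolute
constant that may decrease from line to line. A \emph{potential} is a measurable function
$V(t,x)$ whose values are $\R$-linear maps of $\C$.

Let $L^aL^p=L^a_t(\R;L^p_x)$. We use the spaces
\[
 X_0=L^2L^6,\qquad Y_0=L^2L^{6/5},\qquad X=L^\infty L^{5,\infty},\qquad
 Y=L^\infty L^{15/13,\infty},
\]
where $L^{p,\infty}$ is weak $L^p$. A potential in $L^\infty L^{3/2}$ maps $X_0$ to $Y_0$ and
$X$ to $Y$. Choose $\psi\in C_c^\infty((\frac12,2))$ with $\sum_\tau\psi(t/\tau)=1$ for
$t>0$, and set
\[
 \cG_\tau f(t)=-i\int\psi\Big(\frac{t-s}\tau\Big)e^{i(t-s)\Delta}f(s)\,ds,
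 \qquad \cG=\sum_\tau\cG_\tau .
\]
The endpoint Strichartz estimates \cite{KT} read
\begin{equation}\label{eq-str}
 \|e^{it\Delta}\phi\|_{X_0}\lesssim\|\phi\|_2,\qquad
 \|\cG f\|_{X_0\cap L^\infty L^2}\lesssim\|f\|_{Y_0}.
\end{equation}

\subsection{Bounds that are uniform in time}

The next lemma combines the dyadic decomposition of Keel and Tao \cite{KT} with a weak-type
summation of the kind used by Meyer \cite{Me} for the Navier-Stokes equations. Let $\cT$ be
the closed triangle with vertices $(1,0)$, $(\frac56,\frac12)$, $(\frac12,\frac12)$, and let
$\cQ$ be the convex hull of $\cT$ and $(\frac12,\frac16)$.

\begin{lemma}\label{lm-dyadic}
With $\beta=1-\frac32(\frac1p-\frac1r)$, we have
\begin{align}
 \|\cG_\tau f(t)\|_r&\lesssim\tau^{\beta-1/2}\|f\|_{L^2([t-2\tau,t];L^p)}
 &&\text{if }(\tfrac1p,\tfrac1r)\in\cT,\label{eq-T}\\
 \|\cG_\tau f\|_{L^2L^r}&\lesssim\tau^\beta\|f\|_{L^2L^p}
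 &&\text{if }(\tfrac1p,\tfrac1r)\in\cQ,\label{eq-Q}\\
 \|\cG f\|_X&\lesssim\|f\|_Y.\label{eq-XY}
\end{align}
\end{lemma}

\begin{proof}
At the three vertices of $\cT$, \eqref{eq-T} follows from the dispersive estimate, from
\eqref{eq-str}, and from unitarity, respectively. Integration in $t$ gives \eqref{eq-Q} at
these points, and duality gives it at $(\frac12,\frac16)$. We then interpolate.

Let $4<r<6$ and $\frac1p=\frac1r+\frac23$. Then $(\frac1p,\frac1r)$ is interior to $\cT$ and
$\beta=0$. For $\frac1{r_\pm}=\frac1r\pm\eps$ with $\eps$ small, \eqref{eq-T} gives
\begin{equation}\label{eq-pm}
 \|\cG_\tau f\|_{L^\infty L^{r_\pm}}\lesssim\tau^{\pm3\eps/2}\|f\|_{L^\infty L^p}.
\end{equation}
For arbitrary $\tau_0$, sum the terms with $\tau\le\tau_0$ in $L^{r_+}$ and the others in
$L^{r_-}$. This bounds $\cG f(t)$ in $(L^{r_+},L^{r_-})_{1/2,\infty}=L^{r,\infty}$.
Marcinkiewicz interpolation between two values of $r$ on either side of $5$ now gives
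\eqref{eq-XY}. The $L^\infty_t$ norm does not interfere, since $f$ is split at a height
independent of $t$.
\end{proof}

In particular, $\cG$ is defined on $Y+Y_0$, and it commutes with convolutions in time by
finite measures.

\subsection{A gain at high time frequency}

We will need to treat large potentials that vary slowly in time. Define
\[
 \|b\|_\cV=\|b\|_{L^\infty(\Hc\cap L^4)}+\sup_NN^{-3/2}\|\partial_tP_Nb\|_{L^\infty L^2}.
\]

\begin{lemma}\label{lm-gain}
Let $4<r\le6$, $\frac1p=\frac1r+\frac23$ and $\frac1m=\frac1r+\frac13$. There is
$\delta=\delta(r)>0$ such that, for $\|b\|_\cV\le1$ and $\omega\ge1$,
\[
 \|b\,\cG_\tau Q_{>\omega}f\|_{L^2L^m}\lesssim\omega^{-\delta}[\tau]^\delta\|f\|_{L^2L^p}.
\]
\end{lemma}

\begin{proof}
Let $A_N$ be the norm of $(P_Nb)\cG_\tau Q_{>\omega}:L^2L^p\to L^2L^m$. For $a$ near $3$ we
have $\|P_Nb\|_{L^\infty L^a}\lesssim N^{1-3/a}\langle N\rangle^{-1/8}$. This follows from
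Bernstein's inequality if $N\le1$, and from interpolation between $L^2$ and $L^4$ if $N\ge1$.
The point $(\frac1p,\frac1r)$ is interior to $\cQ$. H\"older's inequality with
$\frac1a=\frac13\mp\eps$ and \eqref{eq-Q} with $r_\pm$ therefore give
\begin{equation}\label{eq-AN1}
 A_N\lesssim\langle N\rangle^{-1/8}[N^2\tau]^{3\eps/2}.
\end{equation}
We claim that also
\begin{equation}\label{eq-AN2}
 A_N\lesssim(N^2/\omega)^\delta[N^2\tau]^{-C}.
\end{equation}
Its proof uses only the scale invariant bounds $\|P_Nb\|_2\lesssim N^{-1/2}$ and
$\|\partial_tP_Nb\|_2\le N^{3/2}$. We may thus rescale to $N=1$. If the rescaled $\omega$ is
less than $1$, the claim follows from \eqref{eq-AN1}, so let $\omega\ge1$.

We first bound the operator on $L^2L^2$. Where $|\xi|^2\le\omega/2$, the symbol of
$\cG_\tau Q_{>\omega}$ is $O(1/\omega)$. The remaining frequencies split into three regions
in which $\xi_j^2\ge\omega/6$ for some $j$. If $\widehat\phi$ is supported in such a region,
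and $x'$ denotes the two other coordinates, the local smoothing estimate \cite{KPV} states
\[
 \|e^{it\Delta}\phi\|_{L^\infty_{x_j}L^2_{t,x'}}\lesssim\omega^{-1/4}\|\phi\|_2 .
\]
On an interval $J$ of length $3\tau$, Bernstein's inequality in $x'$ and the bound on
$\partial_tP_1b$ give $\|P_1b\|_{L^2_{x_j}L^\infty_{t\in J,x'}}\lesssim1+\tau$. Cut the source
into time intervals of length $\tau$ and apply Minkowski's inequality on each. The outputs
have bounded overlap in time, so the norm on $L^2L^2$ is
$O(\omega^{-1/4}(1+\tau)^{3/2})$.

At all exponents near $(\frac1p,\frac1m)$, the norm is $O([\tau]^{-C})$ by \eqref{eq-Q}. Since
$(\frac1p,\frac1m)$ lies strictly between $(\frac12,\frac12)$ and such a point, interpolation
proves \eqref{eq-AN2}.

A geometric mean of \eqref{eq-AN1} and \eqref{eq-AN2}, with a small weight on the latter,
gives
\[
 A_N\lesssim\langle N\rangle^{-1/10}(N^2/\omega)^{2\delta}[N^2\tau]^\delta
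\]
for some $0<\delta\le\frac1{100}$. As $[N^2\tau]\le[\tau]/[N]^2$, we can sum over $N$.
\end{proof}

In the norms that are uniform in time, we obtain a gain after two applications of $\cG$.
A second Duhamel iteration is also used, with different estimates, in \cite{LZ}.

\begin{proposition}\label{prop-gain}
Let $\|b\|_\cV\le1$, $\omega\ge1$, and let $V$ be a potential with $|V|\le|b|^2$. Then
\begin{align}
 \|b\,\cG Q_{>\omega}f\|_{L^2L^2}&\lesssim\omega^{-\delta}\|f\|_{Y_0},\label{eq-gain0}\\
 \|\cG(V\cG Q_{>\omega}f)\|_X&\lesssim\omega^{-\delta}\|f\|_Y.\label{eq-gain1}
\end{align}
\end{proposition}

\begin{proof}
For \eqref{eq-gain0}, sum Lemma \ref{lm-gain} with $r=6$ over $\tau$.

Now let $4<r<6$, $\frac1p=\frac1r+\frac23$ and $\|f\|_{L^\infty L^p}\le1$. Fix $t$, and put
\[
 I_{\tau',\tau}=\|\cG_{\tau'}(V\cG_\tau Q_{>\omega}f)(t)\|_r .
\]
Using \eqref{eq-pm}, $V\in L^\infty L^{3/2}$ and then \eqref{eq-T}, we find
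$I_{\tau',\tau}\lesssim[\tau/\tau']^{3\eps/2}$. We claim that
\begin{equation}\label{eq-I}
 I_{\tau',\tau}\lesssim(1+\tau/\tau')^{1/2}\,\omega^{-\delta}[\tau]^\delta .
\end{equation}
If $\tau\le\omega^{-1/2}$, we use \eqref{eq-pm} with $r_+$, and $V\in L^\infty L^a$ with
$\frac1a=\frac23-\eps$. This gives $I_{\tau',\tau}\lesssim\tau^{3\eps/2}$, which suffices.

If $\tau>\omega^{-1/2}$, we split $f$ according to whether $|s-t|\le4(\tau+\tau')$. The near
part obeys \eqref{eq-I}, by \eqref{eq-T} for $\cG_{\tau'}$ and Lemma \ref{lm-gain}. Only the
values of $Q_{>\omega}f$ on $[t-2\tau-2\tau',t]$ enter $I_{\tau',\tau}$. There, the far part
contributes $O((\omega\tau)^{-1})$ in $L^p$, by the decay of the kernel of $Q_{\le\omega}$.
Its contribution to $I_{\tau',\tau}$ is of the same order by \eqref{eq-T}, and
$(\omega\tau)^{-1}\le\omega^{-1/4}[\tau]^{1/2}$. This proves \eqref{eq-I}.

A geometric mean of the two bounds on $I_{\tau',\tau}$ sums to $O(\omega^{-\delta})$.
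Interpolation in $r$, as in Lemma \ref{lm-dyadic}, yields \eqref{eq-gain1}.
\end{proof}

\section{Proof of Theorem \ref{thm-weak}}\label{sec-weak}

The following lemma is essentially contained in the work of Luo and Zheng \cite{LZ}. We give
a short proof based on \eqref{eq-XY}. Measuring the difference of two solutions in a space of
negative order goes back to \cite{FT}.

\begin{lemma}\label{lm-point}
If a weak solution $u$ is continuous in the $\Hc$ norm at $t_0$, then
$u(t)=S_{t-t_0}u(t_0)$ for $t$ near $t_0$.
\end{lemma}

\begin{proof}
Let $\|w\|_*=\sup_{N\ge1}N^{-2/5}\|P_{\le N}w\|_{L^{5,\infty}}\lesssim\|w\|_3$. We first show
that
\begin{equation}\label{eq-prod}
 \|P_{\le N}(ghw)\|_{L^{15/13,\infty}}\lesssim N^{2/5}\|g\|_\Hc\|h\|_\Hc\|w\|_*,\qquad N\ge1 .
\end{equation}
Write $gh=P_{\le N}(gh)+\sum_{L>N}P_L(gh)$. In the first term we may replace $w$ by
$P_{\le4N}w$, and we use $gh\in L^{3/2}$. In the $L$-th term we may replace $w$ by
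$P_{\le4L}w$, whose $L^{11/2}$ norm is $O(L^{5/11}\|w\|_*)$. The operator
$P_{\le N}:L^1\to L^{15/13}$ has norm $O(N^{2/5})$. It thus remains to check that
\[
 \sum_LL^{5/11}\|P_L(gh)\|_{11/9}\lesssim\|g\|_\Hc\|h\|_\Hc .
\]
For $N_2\le N_1$, the product $P_{N_1}g\,P_{N_2}h$ contributes only to $L\lesssim N_1$.
Its contribution is at most a constant times
\[
 N_1^{5/11}\|P_{N_1}g\|_2\|P_{N_2}h\|_{22/7}
 \lesssim(N_2/N_1)^{1/22}\|P_{N_1}g\|_\Hc\|P_{N_2}h\|_\Hc .
\]
Schur's test and symmetry prove \eqref{eq-prod}.

Let $\phi=u(t_0)$, $v=S_{t-t_0}\phi$ and $w=u-v$. Then
\[
 F(u)-F(v)=\lambda(|u|^2+|v|^2)w+\lambda uv\,\bar w .
\]
Choose $\phi_1$ with $\widehat\phi_1\in C_c^\infty$ and $\|\phi-\phi_1\|_\Hc<\eps\le1$. On a
short interval $J$ starting at $t_0$, both $u$ and $v$ stay within $\eps$ of $\phi_1$. We
replace them by $\phi_1$ in the coefficients, and bound the error by \eqref{eq-prod} and
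\eqref{eq-XY}. The resulting potential $V_1$ is Schwartz with compact Fourier support, so
$\|P_{\le N}(V_1w)\|_{5/4}\le C_{\phi_1}N^{2/5}\|w\|_*$. To this term we apply
$\|e^{it\Delta}\|_{L^{5/4}\to L^5}\lesssim|t|^{-9/10}$. Altogether,
\[
 \sup_J\|w\|_*\le\Big(C\eps(1+\|\phi\|_\Hc)+C_{\phi_1}|J|^{1/10}\Big)\sup_J\|w\|_* .
\]
Choosing first $\eps$ and then $|J|$ small gives $w=0$ on $J$. Times before $t_0$ are treated
by time reversal.
\end{proof}

We now deduce Theorem \ref{thm-weak} from Theorem \ref{thm-blowup}. We may assume that $I$ is
compact. Let $\Sigma\subset I$ be the closed set of times that have no relative neighborhood
on which $u$ is strong, and suppose that $\Sigma\ne\emptyset$. The function $\|u(t)\|_\Hc$ is
lower semicontinuous. By Baire's theorem, its restriction to $\Sigma$ is continuous at some
$t_0\in\Sigma$. Since $u$ is weakly continuous, $u|_\Sigma$ is then norm continuous at $t_0$.

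For $t\in I\setminus\Sigma$, let $s$ be the point of $\Sigma$ between $t_0$ and $t$ that is
closest to $t$. Between $s$ and $t$, the solution is strong and bounded in $H^{1/2}$. By
Theorem \ref{thm-blowup} and its time reversed form, this strong solution extends beyond $s$.
Weak continuity gives $u(t)=S_{t-s}u(s)$. As $t\to t_0$ we have $s\to t_0$ and
$u(s)\to u(t_0)$, so $u(t)\to u(t_0)$ in $\Hc$ by (S1). Lemma \ref{lm-point} now shows that
$t_0\notin\Sigma$, a contradiction. \qed

The rest of the paper is devoted to Theorem \ref{thm-blowup}.

\section{Solutions of nonpositive energy}\label{sec-liouville}

Let $\cA_M$ be the set of $g\in\cH\setminus\{0\}$ such that $E(g)\le0$ and $\|S_tg\|_\Hc\le M$
for $0\le t<T_+(g)$. It is invariant under translations, scaling and the forward flow.

\begin{proposition}\label{prop-liouville}
The set $\cA_M$ is empty for every $M$.
\end{proposition}

For radial functions this follows from \cite{MR}. Yang \cite{Y} recently proved finite-time
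blowup for nonradial $H^1$ data of nonpositive energy. Here, however, $g$ may have infinite
mass, and we must also exclude finite-time blowup with bounded norm. We use the minimal
counterexample method of Kenig and Merle \cite{KeM}; see also \cite{KV}.

\begin{lemma}\label{lm-extract}
Let $g_n$ be bounded in $\cH$, with $\limsup E(g_n)\le0$ and $\liminf\|g_n\|_4>0$. Then a
subsequence converges weakly, after translations, to some $g\ne0$ with $E(g)\le0$.
\end{lemma}

\begin{proof}
This is the usual decomposition into translated profiles, as in \cite{HK}. Summing the
Sobolev inequality over unit cubes $\Box$ gives
\[
 \|h\|_4^4\lesssim\|h\|_\cH^3\,\sup_\Box\|h\|_{L^4(\Box)} .
\]
Starting with $g_n$, we repeatedly center the remainder at a cube that maximizes the $L^4$
norm, take a weak limit $g^j$ along a subsequence, and subtract it. We stop if the remainder
tends to zero in $L^4$. The centers diverge from each other, so each $g^j$ is a nonzero weak
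limit of translates of $g_n$. By Rellich's theorem, the remainder $h$ before step $j$ has
$\limsup\|h\|_4^4\lesssim\|g^j\|_4$. Hilbert space orthogonality and the Brezis-Lieb lemma then
give, along a diagonal subsequence,
\[
 \sum_j\|\nabla g^j\|_2^2\le\lim\|\nabla g_n\|_2^2,\qquad
 \sum_j\|g^j\|_4^4=\lim\|g_n\|_4^4>0 .
\]
The sum $\sum_jE(g^j)$ is therefore nonempty and nonpositive.
\end{proof}

Suppose that Proposition \ref{prop-liouville} fails. Then $\lambda=-1$, and
$M_*=\inf\{M:\cA_M\ne\emptyset\}$ is finite. It is positive, because $E(g)\le0$ implies
\begin{equation}\label{eq-GN}
 2\|\nabla g\|_2^2\le\|g\|_4^4\lesssim\|g\|_\Hc^2\|\nabla g\|_2^2 .
\end{equation}

\subsection{A compact solution}

\begin{lemma}\label{lm-below}
Let $M<M_*$. A strong solution with $u(0)\in\cH$ and $\sup_{[0,T]}\|u\|_\Hc\le M$ satisfies
$\sup_{[0,T]}\|\nabla u\|_2\le C(M)\|\nabla u(0)\|_2$.
\end{lemma}

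\begin{proof}
Otherwise, after shortening the intervals and rescaling, there are such solutions $u_n$ on
$[0,T_n]$ with
\[
 \|\nabla u_n(0)\|_2\to0,\qquad \max_{[0,T_n]}\|\nabla u_n\|_2=\|\nabla u_n(T_n)\|_2=1 .
\]
Then $E(u_n)\to0$ and $\|u_n(T_n)\|_4^4\to2$, while $T_n\to\infty$ by (S3). Apply Lemma
\ref{lm-extract} to $\overline{u_n(T_n)}$, and (S5) and (S4) to the corresponding translates
of $\overline{u_n(T_n-t)}$. This produces an element of $\cA_M$, which is impossible.
\end{proof}

\begin{lemma}\label{lm-PS}
Let $g_n\in\cA_{M_n}$, with $M_n\to M_*$ and $\|\nabla g_n\|_2=1$. After translations, a
subsequence converges strongly in $\Hc$ to an element of $\cA_{M_*}$.
\end{lemma}

\begin{proof}
By \eqref{eq-GN} and Lemma \ref{lm-extract}, we may assume $g_n\rightharpoonup g\ne0$ with
$E(g)\le0$. Suppose that $\|g_n-g\|_\Hc$ stays away from zero. Put $U=S_tg$ and
$R_n=S_t(g_n-g)$. By the small data theory, the $\Hc$ norms of $U$ and $R_n$ are at least
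some $c>0$ throughout their lifespans. Fix $0<M'<M_*$ with $M'^2>M_*^2-c^2$.

Call $T\ge0$ good if $U$ and $R_n$, for large $n$, exist on $[0,T]$ with uniform bounds in
$\cH$. Clearly $T=0$ is good. If $T$ is good, (S5) and (S4) show that
$R_n(t)\rightharpoonup0$ uniformly on $[0,T]$. By Rellich's theorem,
\[
 e_n=F(U+R_n)-F(U)-F(R_n)\to0\quad\text{in }L^2([0,T];L^{6/5}).
\]
Since $\nabla e_n$ is bounded in this space, $|\nabla|^{1/2}e_n\to0$ there as well.
Now (S2) applies to $U+R_n$, and gives
\[
 \|U(t)\|_\Hc^2+\|R_n(t)\|_\Hc^2=\|S_tg_n\|_\Hc^2+o(1)\le M_*^2+o(1)
\]
uniformly on $[0,T]$. So both norms are at most $M'$ for large $n$. By Lemma \ref{lm-below},
both gradients are bounded by $2C(M')$. By (S3), $T+\tau_0$ is good for some $\tau_0>0$
independent of $T$.

Thus all $T$ are good and $g\in\cA_{M'}$, a contradiction. Hence $g_n\to g$ strongly along a
subsequence, and $g\in\cA_{M_*}$ by (S1).
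\end{proof}

Take $g\in\cA_{M_*}$, and let $U(t)=S_tg$ and $N(t)=\|\nabla U(t)\|_2^2$. Choose $x(t)$ so
that
\[
 h_t=N(t)^{-1}U\big(t,x(t)+\cdot/N(t)\big)
\]
has its largest $L^3$ norm over unit balls on the ball centered at $0$. By Lemma \ref{lm-PS},
the closure $\cC$ of $\{h_t:0\le t<T_+\}$ is a compact subset of $\Hc\setminus\{0\}$.

Let $t'=t+sN(t)^{-2}$ with $0\le s\le c_0/16$. Applying (S3) in both directions gives
$N(t')\sim N(t)$. The functions $S_sh_t$ also lie in a compact subset of
$\Hc\setminus\{0\}$. Comparing the $L^3$ concentration of $S_sh_t$ and $h_{t'}$, we get
$N(t)|x(t')-x(t)|\lesssim1$. We replace $x(t)$ by its linear interpolant at the times
$t_{k+1}=t_k+c_0N(t_k)^{-2}/16$, $t_0=0$. This preserves compactness, and achieves
\begin{equation}\label{eq-speed}
 |x'(t)|\lesssim N(t).
\end{equation}

\subsection{Virial and center of mass estimates}

Let $j(h)=\im(\bar h\nabla h)$, and let $\mathbf p=\int j(U)$ be the conserved momentum,
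understood as a pairing of $\Hc$ with $\dot H^{-1/2}$. Multiplication by $a\in C_c^\infty$ is
bounded on $L^2$ and $\dot H^1$, and so on $\Hc$. Hence, uniformly in $y$ and $R$,
\begin{equation}\label{eq-mom}
 \Big|\int a\Big(\frac{x-y}R\Big)j(h)\,dx\Big|\le C_a\|h\|_\Hc^2 .
\end{equation}

The virial identity will force $x(t)$ to move against the direction of $\mathbf p$. We then
show that this is incompatible with the transport of mass.

\begin{lemma}\label{lm-rigid}
There is $T_*<\infty$ such that $|J|\min_JN^2\le T_*$ for all compact intervals
$J\subset[0,T_+)$.
\end{lemma}

\begin{proof}
Rescaling $U$ changes neither $\cC$, nor $\mathbf p$, nor \eqref{eq-speed}. We therefore
assume $N\ge1$ on $J$, and bound $|J|$.

Let $a$ be smooth and radial, equal to $|x|^2/2$ for $|x|\le1$, constant for large $|x|$, and
with $\nabla^2a\le1$. Put $a_R=R^2a((x-x(t))/R)$ and $Z(t)=\int\nabla a_R\cdot j(U)$. Then
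$|Z|\lesssim R$ by \eqref{eq-mom}, and the virial identity reads
\begin{align*}
 Z'={}&2\int\nabla^2a_R(\nabla\bar U,\nabla U)-\frac12\int\Delta a_R|U|^4
 -\frac12\int\Delta^2a_R|U|^2\\
 &-x'\cdot\int\nabla^2a_R\,j(U).
\end{align*}
The first line is at most
\[
 2N-\tfrac32\|U\|_4^4+CN\|U\|_{L^3(|x-x(t)|>R)}^2+C/R,
\]
and $\|U\|_4^4\ge2N$. As $R\to\infty$, the $L^3$ tail tends to zero and
$\int\nabla^2a_R\,j(U)\to\mathbf p$. Both limits are uniform, by the compactness of $\cC$,
\eqref{eq-mom} and $N\ge1$. In view of \eqref{eq-speed}, we can fix $R$, independently of $J$,
so that
\begin{equation}\label{eq-Z}
 Z'\le-N/2-x'\cdot\mathbf p .
\end{equation}
If $\mathbf p=0$, this gives $|J|\lesssim R$.

Otherwise, let $e=-\mathbf p/|\mathbf p|$ and $\zeta=e\cdot x(t)-Z/|\mathbf p|$. Then
$\zeta'\ge0$ by \eqref{eq-Z}, and $|\zeta-e\cdot x(t)|\lesssim R/|\mathbf p|$. Take a
nondecreasing $\varphi$ with $\varphi'\in C_c^\infty(\R)$ and $\varphi'(0)=1$. For large
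$\rho$, put $U_+=P_{>1/\rho}U$, $U_-=U-U_+$, and
\[
 W(t)=\rho\int\varphi\Big(\frac{e\cdot x-\zeta(t)}\rho\Big)|U_+|^2dx .
\]
Then $|W|\lesssim\rho^2$. The term of $W'$ that contains $\zeta'$ is nonpositive, so
\begin{equation}\label{eq-W}
 W'\le2\int\varphi'\Big(\frac{e\cdot x-\zeta}\rho\Big)e\cdot j(U_+)\,dx
 +C\rho\big\|\im\big(\bar U_+P_{>1/\rho}F(U)\big)\big\|_1 .
\end{equation}
Since $\im(\bar UF(U))=0$, the last term is at most a constant times
\[
 \rho\|U_-\|_\infty\|F(U)\|_1+\rho\|U_+\|_2\|P_{\le1/\rho}F(U)\|_2
 \lesssim\Big(\int\frac{|\xi|\,|\widehat U|^2}{1+\rho|\xi|}\,d\xi\Big)^{1/2}.
\]
This tends to zero uniformly as $\rho\to\infty$.

For the first term of \eqref{eq-W}, consider the quadratic forms
\[
 h\mapsto\int\varphi'(e\cdot x/\rho'-s)\,j(P_{>1/\rho'}h)\,dx .
\]
They are uniformly bounded on $\Hc$, as one sees by rescaling to $\rho'=1$, where
$P_{>1}h\in H^{1/2}$. As $\rho'\to\infty$ and $s\to0$, they converge to $\int j(h)$ on a dense
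set, and hence uniformly on $\cC$. We use this with $\rho'=\rho N(t)$ and
$s=(\zeta-e\cdot x(t))/\rho$. The first term thus tends uniformly to $-2|\mathbf p|$.

For a fixed large $\rho$ we obtain $W'\le-|\mathbf p|$, and so $|J|\lesssim\rho^2/|\mathbf p|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-liouville}]
Let $m(t)=\int q(|x-y|/R)|U(t)|^2dx$. By \eqref{eq-mom}, $|m'|\lesssim1/R$.

If $T_+<\infty$, then $N(t)\to\infty$ by (S3). Compactness of $\cC$ in $L^3$ gives $m(t)\to0$
for fixed $y$ and $R$. Thus $m(0)\lesssim T_+/R$, and $R\to\infty$ shows that $g=0$.

If $T_+=\infty$, Lemma \ref{lm-rigid} provides times $t_n$ with
$N_n:=N(t_n)=\min_{[0,t_n]}N\to0$ and $t_nN_n^2\le T_*$. Take $y=x(t_n)$ and $R=A/N_n$. By
compactness, $N_nm(t_n)\ge c>0$ for all large $A$ and all $n$. Since $g\in L^3$, we have
$m(0)=o(R)$ as $R\to\infty$, uniformly in $y$. Therefore
\[
 c\le N_nm(0)+Ct_nN_n^2/A\le o(1)+CT_*/A\qquad(n\to\infty),
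\]
which is false for large $A$.
\end{proof}

\section{Recursive bounds in time frequency}\label{sec-rec}

This section and the next prove the following almost conservation law. Truncated energies
of this kind originate in the $I$-method \cite{CKSTT}. What we need here is the exponential
length of the time interval.

\begin{proposition}\label{prop-energy}
For each $M$ there are $\eta,c,K_*>0$ with the following property. Let $u$ be a strong
solution on $[0,T]$ with $u_0=u(0)\in H^{1/2}$, let $K\ge K_*$, and suppose that
\[
 \sup_{[0,T]}\|u\|_\Hc\le M,\qquad \sup_{[0,T]}\|P_{>1}u\|_3\le\eta,\qquad
 D:=\|\min(|\nabla|,K)u_0\|_2\le1 .
\]
If $T\le e^{cK}$, then for all $t\in[0,T]$,
\[
 \|\nabla P_{\le K}u(t)\|_2\le C(M),\qquad |E(P_{\le K}u(t))|\le C(M)(D+K^{-\delta}).
\]
\end{proposition}

\subsection{Setup of the proof}

Implicit constants may now depend on $M$. Let $\Omega=K^2$, $\chi=\mathbf 1_{[0,T]}(t)$ and
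$\ell=e^{it\Delta}u_0$. We extend $u$ to all times by the free flow, so that
\[
 u=\ell+\cG f,\qquad f=\chi F(u).
\]
By (S3), $u\in X_0$ and $f\in Y_0$, although we have no bounds on these norms.

Since $\|f\|_{L^\infty L^1}\lesssim1$, the equation gives
$\|\partial_tP_Nu\|_2\lesssim N^{3/2}$. Combining this with $\|P_Nu\|_2\lesssim N^{-1/2}$ and
summing over $N$, we get
\begin{equation}\label{eq-L2}
 \|Q_{>\omega}u\|_{L^\infty L^2}+\omega^{-1}\|\partial_tQ_{\le\omega}u\|_{L^\infty L^2}
 \lesssim\omega^{-1/4}.
\end{equation}

\begin{lemma}\label{lm-split}
If $\eta$ is small, there are decompositions $u=w+z$ and $f=f_1+f_2$ with
\begin{equation}\label{eq-split}
 \|w\|_X+\|f_1\|_Y\lesssim1,\qquad \|z\|_{X_0}+\|f_2\|_{Y_0}\lesssim K^{-1}.
\end{equation}
Moreover, for all $N\ge2$,
\begin{equation}\label{eq-nojump}
 N^{-1}\|P_Nu\|_{L^\infty L^\infty}\lesssim N^{-2/5}+\|P_{>1}u_0\|_\Hc .
\end{equation}
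\end{lemma}

\begin{proof}
Distinguishing whether $|P_{>1}u|>|P_{\le1}u|$, we write $f=Vu+f_*$ with
$|V|\le4\chi|P_{>1}u|^2$ and $|f_*|\le8\chi|P_{\le1}u|^3$. Then
$\|V\|_{L^\infty L^{3/2}}\le4\eta^2$, $\|f_*\|_Y\lesssim1$ and $f_*\in Y_0$. By \eqref{eq-str}
and \eqref{eq-XY}, Neumann series solve
\[
 w=P_{\le N}\ell+\cG(Vw+f_*)\ \text{ in }X\cap X_0,\qquad
 z=P_{>N}\ell+\cG(Vz)\ \text{ in }X_0 .
\]
Uniqueness in $X_0$ gives $u=w+z$. Since $\dot H^{9/10}\subset L^5$,
\[
 \|w\|_X\lesssim1+\|P_{\le N}u_0\|_{\dot H^{9/10}},\qquad
 \|z\|_{X_0\cap L^\infty L^2}\lesssim\|P_{>N}u_0\|_2 .
\]
Taking $N=K$ and $f_2=Vz$ gives \eqref{eq-split}. For general $N$, Bernstein's inequality
bounds the left side of \eqref{eq-nojump} by
$N^{-2/5}\|w\|_X+N^{1/2}\|z\|_{L^\infty L^2}$, and \eqref{eq-nojump} follows.
\end{proof}

Let $1\le\omega\le\Omega$. The kernels of $Q_{\le\omega}$ and
$\omega^{-1}\partial_tQ_{\le\omega}$ have $L^1$ norm $O(1)$ and $L^2$ norm $O(K)$. By
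\eqref{eq-split}, these operators map $u$ into a bounded subset of
$L^\infty(L^3\cap(L^{5,\infty}+L^6))$. Using also \eqref{eq-L2}, we obtain for $3\le a<5$
\begin{equation}\label{eq-La}
\begin{gathered}
 \|Q_{\le\omega}u\|_{L^\infty L^a}+\omega^{-1}\|\partial_tQ_{\le\omega}u\|_{L^\infty L^a}
 \lesssim1,\\
 \|\partial_tQ_{\le\omega}u\|_{L^\infty L^3}\lesssim\omega^{11/12}.
\end{gathered}
\end{equation}
In particular, $Q_{\le\omega}u$ is bounded in $\cV$. So is $P_{\le1}u$. We also note that
\begin{equation}\label{eq-chi}
 \|Q_{>\omega}\chi\|_{L^a(\R)}\lesssim\omega^{-1/a},\qquad1\le a\le\infty,
\end{equation}
uniformly in $T$, and that $L^{5,\infty}\subset L^4+L^6$ implies
\begin{equation}\label{eq-conv}
 \|Vh\|_{6/5}\lesssim\|V\|_{L^{3/2}\cap L^{12/7}}\|h\|_{L^{5,\infty}} .
\end{equation}

\subsection{Approximation by band-limited functions}

Let $\omega_*$ be a large constant depending on $M$, and let $K_*^2\ge11\omega_*$. Choose
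$\omega_0\in[\omega_*,\kappa\omega_*)$ so that $\Omega$ is one of the numbers
$L_j=\kappa^j\omega_0$. With $\delta$ from Proposition \ref{prop-gain}, put
\[
 \cK=\cG Q_{>\omega_0/2},\qquad \theta=\omega_0^{-\delta/2},\qquad
 \varrho(\omega)=e^{-\sqrt{\omega/\omega_0}},
\]
and define $\|g\|_{Y_*}=\theta\|g\|_Y+\|\cK g\|_X$. Then $\|g\|_{Y_*}\lesssim\|g\|_Y$.

Let $\cE_\omega$ be the space of tempered distributions with time frequencies in
$[-\omega,\omega]$. We measure the distance to $\cE_\omega$ by the seminorm
\[
 d_\omega(g)=\inf\Big\{\varrho(\omega)^{-1}\|g_1\|_{Y_*}+\omega^{1/2}\|g_2\|_{Y_0}\ :\
 g-g_1-g_2\in\cE_\omega\Big\}.
\]
The part $g_1$ is very small but need not decay in time. The part $g_2$ is larger but square
integrable in time. It accounts for the rough initial data and for the cutoff $\chi$.

\begin{lemma}\label{lm-main}
If $\eta$ is small and $\omega_*$ is large, depending only on $M$, then $d_\omega(f)\lesssim1$
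for $\omega_0\le\omega\le\Omega$.
\end{lemma}

\begin{proof}
Let $A(\omega)=1+\sup_{\omega_0\le\nu\le\omega}d_\nu(f)$, and let $\Lambda\ge10$ be a further
constant. In this proof, implicit constants do not depend on $\eta$, $\omega_0$ or $\Lambda$.
By \eqref{eq-split}, $A(\omega)$ is finite, and
\begin{equation}\label{eq-base}
 A(\omega)\lesssim e^{\sqrt\Lambda}\qquad\text{for }\omega\le\Lambda\omega_0 .
\end{equation}
Now fix $\Lambda\omega_0\le\omega\le\Omega$, and write $A=A(\omega)$.

\emph{Step 1: Consequences of the definition of $A$.} For $\omega_0\le\nu\le\omega$, choose
$g_1,g_2$ that come within $1$ of the infimum defining $d_\nu(f)$, and set
\begin{equation}\label{eq-r}
 r_1^\nu=\cK g_1,\qquad r_2^\nu=Q_{>\nu/2}\ell+\cK g_2 .
\end{equation}
Then $u-r_1^\nu-r_2^\nu\in\cE_\nu$. Let $\Pi$ denote any smooth multiplier in time whose
kernel is a measure of mass $O(1)$. If its symbol vanishes on $[-\nu,\nu]$, then
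$\Pi u=\Pi r_1^\nu+\Pi r_2^\nu$. In any case, \eqref{eq-QP}, \eqref{eq-str} and $D\le1$ give
\begin{equation}\label{eq-R1}
 \|\Pi r_1^\nu\|_X\lesssim A\varrho(\nu),\qquad \|\Pi r_2^\nu\|_{X_0}\lesssim A\nu^{-1/2}.
\end{equation}
Suppose that $|V|\lesssim\chi|u|^2+|b_1|^2+|b_2|^2$, with $b_1,b_2$ bounded in $\cV$. With
$\theta_1=\eta^2+\theta$, we claim that
\begin{equation}\label{eq-R2}
 \|V\Pi r_1^\nu\|_{Y_*}\lesssim\theta_1A\varrho(\nu),\qquad
 \|V\Pi r_2^\nu\|_{Y_0}\lesssim(1+\theta_1A)\nu^{-1/2}.
\end{equation}
Indeed, $V$ is a sum of potentials dominated either by $\chi|P_{>1}u|^2$, or by $|b|^2$ with
$b$ bounded in $\cV$. For the first kind, \eqref{eq-R1} and H\"older's inequality give the
factor $\eta^2$. For the second kind, Proposition \ref{prop-gain} gives
\[
 \|V\cK g\|_{Y_*}\lesssim\theta\|\cK g\|_X+\theta^2\|g\|_Y=\theta\|g\|_{Y_*},\qquad
 \|V\cK g\|_{Y_0}\lesssim\theta^2\|g\|_{Y_0}.
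\]
Since $\Pi$ commutes with $\cK$, and the term containing $\ell$ is $O(\nu^{-1/2})$ in $Y_0$,
this proves \eqref{eq-R2}.

With $v=Q_{\le\Omega}u$ and $\chi_0=Q_{\le\omega_0}\chi$, we now estimate the three terms of
\[
 f=\chi\big(F(u)-F(v)\big)+(\chi-\chi_0)F(v)+\chi_0F(v).
\]

\emph{Step 2: The frequencies above $\Omega$.} The first term is $VQ_{>\Omega}u$ with
$|V|\lesssim\chi|u|^2+|v|^2$. By \eqref{eq-R2} with $\nu=\omega$, its seminorm $d_\omega$ is
$O(1+\theta_1A)$.

\emph{Step 3: The time cutoff.} Let $l=Q_{\le\omega/10}u$. Modulo $\cE_\omega$, the second
term equals
\[
 (Q_{>\omega/10}\chi)F(l)+(\chi-\chi_0)V(v-l),\qquad |V|\lesssim|v|^2+|l|^2 .
\]
The first summand is $O(\omega^{-1/2})$ in $Y_0$, by \eqref{eq-La} and \eqref{eq-chi}. In the
second, $v-l=\Pi r_1^\nu+\Pi r_2^\nu$ with $\nu=\omega/10$. We treat $r_2^\nu$ by
\eqref{eq-R2}. By \eqref{eq-chi} and \eqref{eq-conv}, the contribution of $r_1^\nu$ is
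$O(\omega_0^{-1/2}A\varrho(\omega/10))$ in $Y_0$. As $\omega\ge\Lambda\omega_0$, we obtain
\[
 d_\omega\big((\chi-\chi_0)F(v)\big)\lesssim
 1+\big(\theta_1+\sqrt\Lambda\,e^{-\sqrt{\Lambda/10}}\big)A .
\]

\emph{Step 4: Decomposition of the cubic term.} Write $v=\sum_jv_j$, where
$v_0=Q_{\le L_0}u$ and $v_j=(Q_{\le L_j}-Q_{\le L_{j-1}})u$ for $L_0<L_j\le\Omega$. Then
$v_j\in\cE_{L_{j+1}}$. By \eqref{eq-L2} and \eqref{eq-La}, all $v_j$ are bounded in
$L^\infty(L^3\cap L^4)$, and
\begin{equation}\label{eq-vj}
 \|v_j\|_{L^\infty L^2}\lesssim L_j^{-1/4},\qquad
 \|v_j\|_{L^\infty L^3}\lesssim L_j^{-1/12}\qquad(j\ge1).
\end{equation}
Expand $F(v)$, order the three indices with ties broken by position, and sum over the
largest index. For each pair $i\le j$, this leaves at most six terms
\[
 \lambda\chi_0\,v_i\,v_j\,\Pi u,
\]
in which one of the last three factors is conjugated. Here $\Pi u$ is $\sum_{k\ge j}v_k$ or
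$\sum_{k>j}v_k$.

Put $a_0=0$ and $a_k=\min(L_{k-1},\omega)$ for $k\ge1$, and let
\[
 \nu=\max\big(a_j,\ \omega-L_1-L_{i+1}-L_{j+1}\big).
\]
If $a_j<\omega/5$, then $L_{j+1}\le\omega/4$. Hence $\omega/5\le\nu\le\omega$ in all cases.
We may replace $u$ in the last factor by $r_1^\nu+r_2^\nu$. Indeed, if $\nu=a_j$, then $\Pi$
annihilates the difference. Otherwise the term changes by an element of $\cE_\omega$.

The inequality that closes the recursion is
\begin{equation}\label{eq-key}
 \varrho(\nu)\,\varrho(a_i)^{1/2}\varrho(a_j)^{1/2}\lesssim\varrho(\omega).
\end{equation}
It is trivial if $a_j=\omega$. Otherwise $L_{k+1}\le\frac54a_k+L_1$ for $k=i,j$, because
$\kappa^2<\frac54$. Since $\nu\ge a_j\ge a_i$,
\[
 \Big(\sqrt\nu+\tfrac12\sqrt{a_i}+\tfrac12\sqrt{a_j}\Big)^2
 \ge\nu+\tfrac54(a_i+a_j)\ge\omega-3L_1,
\]
and \eqref{eq-key} follows.

For $i=j=0$, \eqref{eq-R2} and \eqref{eq-key} bound the seminorm $d_\omega$ of the term by
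$O(1+\theta_1A)$.

\emph{Step 5: The terms with $j\ge1$.} By \eqref{eq-R1} and \eqref{eq-vj},
\[
 \|v_iv_j\Pi r_2^\nu\|_{Y_0}\lesssim L_j^{-1/12}A\,\omega^{-1/2}.
\]
To treat $r_1^\nu$, we single out a set of exceptional times. For $1\le k\le j$, Step 1 at
the level $a_k$ gives $v_k=v_k'+v_k''$, with $\|v_k'\|_X\lesssim A\varrho(a_k)$ and
$\|v_k''\|_{X_0}\lesssim Aa_k^{-1/2}$. Let
\[
 \Sigma_k=\{t:\|v_k''(t)\|_6>A\varrho(a_k)\},\qquad \Sigma_0=\emptyset .
\]
The function $s^{1/2}\varrho(s)$ decreases for $s\ge\omega_0$, and $a_k\le\nu$. Chebyshev's
inequality therefore gives
\[
 |\Sigma_k|^{1/2}\lesssim a_k^{-1/2}\varrho(a_k)^{-1}\le\nu^{-1/2}\varrho(\nu)^{-1}.
\]
On $\Sigma=\Sigma_i\cup\Sigma_j$ we use \eqref{eq-conv}, and find
\[
 \|\mathbf 1_\Sigma\,v_iv_j\Pi r_1^\nu\|_{Y_0}
 \lesssim|\Sigma|^{1/2}L_j^{-1/12}A\varrho(\nu)\lesssim L_j^{-1/12}A\,\omega^{-1/2}.
\]

For $t\notin\Sigma_k$, split $v_k(t)$ according to whether $|v_k'|\ge|v_k''|$. Both pieces are
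$O(L_k^{-1/4})$ in $L^2$. One is $O(A\varrho(a_k))$ in $L^{5,\infty}$, and the other is
$O(A\varrho(a_k))$ in $L^6$. Interpolation gives
\[
 \|v_k(t)\|_3\lesssim L_k^{-1/9}(A\varrho(a_k))^{5/9}+L_k^{-1/8}(A\varrho(a_k))^{1/2}
 \lesssim L_k^{-1/12}A\varrho(a_k)^{1/2}.
\]
For $k=0$ we simply use $\|v_0(t)\|_3\lesssim1=\varrho(a_0)^{1/2}$. By \eqref{eq-key},
\[
 \|\mathbf 1_{\R\setminus\Sigma}\,v_iv_j\Pi r_1^\nu\|_Y\lesssim L_j^{-1/12}A^3\varrho(\omega).
\]
Since $\sum_j(j+1)L_j^{-1/12}\lesssim\omega_0^{-1/12}$, the terms with $j\ge1$ contribute
$O(\omega_0^{-1/12}A^3)$ to $d_\omega(f)$.

\emph{Step 6: Choice of the constants.} We have shown that
\[
 d_\omega(f)\le C+C\big(\eta^2+\theta+\sqrt\Lambda\,e^{-\sqrt{\Lambda/10}}\big)A
 +C\omega_0^{-1/12}A^3 .
\]
Fix $\Lambda$ large and $\eta$ small, so that the coefficient of $A$ is at most $\frac12$ for
all large $\omega_0$. Together with \eqref{eq-base}, this gives
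\[
 A(\omega)\le C_1+C_1\omega_0^{-1/12}A(\omega)^3\quad(\omega_0\le\omega\le\Omega),
 \qquad A(\omega_0)\le C_1,
\]
with $C_1$ independent of $\omega_0$. By the definition of $d_\omega$, we have
$A(\omega')\le2A(\omega)$ whenever $\omega\le\omega'\le\omega+1$. Take
$\omega_*^{1/12}\ge(4C_1)^3$. Then $A(\omega)\le2C_1$ implies first $A(\omega')\le4C_1$, and
then $A(\omega')\le2C_1$. By induction, $A(\Omega)\le2C_1$.
\end{proof}

\section{Almost conservation of the energy}\label{sec-energy}

We now prove Proposition \ref{prop-energy}. Its hypotheses pass to subintervals $[0,t]$, so it
suffices to consider $t=T$. We keep the notation $v=Q_{\le\Omega}u$, and write
$\langle\cdot,\cdot\rangle$ for the $L^2_x$ pairing.

\subsection{The energy identity}

We first show that
\begin{equation}\label{eq-id}
 \tfrac12\|\nabla P_{\le K}u(T)\|_2^2-\tfrac12\|\nabla P_{\le K}u_0\|_2^2
 =-\re\int\langle f,\partial_tv\rangle\,dt .
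\end{equation}
Let $g=e^{-iT\Delta}u(T)-u_0=-i\int e^{-is\Delta}f(s)ds$. Then
$(\cG-\cG^*)f=e^{it\Delta}g$. The operator $\partial_tQ_{\le\Omega}$ is skew-adjoint, is
bounded on $X_0$ and $Y_0$, and commutes with $\cG$. On the right side of \eqref{eq-id}, where
$v=Q_{\le\Omega}(\ell+\cG f)$, we may therefore replace $\cG f$ by
$\frac12(\cG-\cG^*)f$. By \eqref{eq-QP}, the right side becomes
$\re\langle\nabla P_{\le K}g,\nabla P_{\le K}(u_0+\frac12g)\rangle$, which proves
\eqref{eq-id}.

Since $\re\langle F(v),\partial_tv\rangle=\frac\lambda4\frac d{dt}\|v\|_4^4$, it follows that
\begin{equation}\label{eq-flux}
\begin{gathered}
 \Big(\tfrac12\|\nabla P_{\le K}u\|_2^2+\tfrac\lambda4\|v\|_4^4\Big)\Big|_{t=0}^{t=T}=-\Phi,\\
 \Phi=\re\int_0^T\langle F(u)-F(v),\partial_tv\rangle\,dt .
\end{gathered}
\end{equation}

\subsection{Bound on the flux}

Put $\nu=\Omega/10$, and
\[
 l=Q_{\le\nu}u,\qquad h=u-l,\qquad h'=v-l,\qquad y=u-v .
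\]
Each of $h$, $h'$, $y$ and $\Omega^{-1}\partial_th'$ has the form $\Pi r_1^\nu+\Pi r_2^\nu$.
Let $c=(11\omega_*)^{-1/2}$. By Lemma \ref{lm-main} and \eqref{eq-R1}, each of these functions
is thus the sum of
\begin{equation}\label{eq-parts}
 \text{a part that is }O(e^{-cK})\text{ in }X
 \quad\text{and a part that is }O(K^{-1})\text{ in }X_0 .
\end{equation}
With $F'$ the real derivative of $F$, we write $\Phi=\Phi_1+\Phi_2+\Phi_3$, where
\begin{gather*}
 \Phi_1=\re\int_0^T\langle F'(l)y,\partial_tl\rangle\,dt,\qquad
 \Phi_2=\re\int_0^T\langle F'(l)y,\partial_th'\rangle\,dt,\\
 \Phi_3=\re\int_0^T\langle F(u)-F(v)-F'(l)y,\partial_tv\rangle\,dt .
\end{gather*}

The integrand of $\Phi_1$ belongs to $L^2(\R)$, and its time frequencies satisfy
$|\sigma|\ge\Omega-3\kappa\nu=0.67\,\Omega$. We may therefore replace the cutoff $\chi$ by
$Q_{>\Omega/2}\chi$. By \eqref{eq-La}, $|l|^2\partial_tl$ is $O(\Omega^{11/12})$ in
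$L^\infty L^{6/5}$ and $O(\Omega)$ in $L^\infty L^{4/3}$. Now \eqref{eq-chi} and
\eqref{eq-parts} give
\[
 |\Phi_1|\lesssim\Omega^{-1}\cdot\Omega\,e^{-cK}+K^{-1}\cdot\Omega^{11/12}K^{-1}
 \lesssim K^{-\delta}.
\]

For $\Phi_2$, note that multiplication by $l$ maps $X$ to $L^\infty L^2$ and $X_0$ to
$L^2L^2$. Since $T\le e^{cK}$,
\[
 \|\chi\,l\,\partial_th'\|_{L^2L^2}\lesssim\Omega\big(e^{-cK/2}+K^{-1}\big)\lesssim K .
\]
By \eqref{eq-r}, the $X_0$ part of $y$ is $Q_{>\Omega}\ell+\cG Q_{>\Omega}g_2$, where
$\|g_2\|_{Y_0}\lesssim K^{-1}$. Hence \eqref{eq-str} and \eqref{eq-gain0} give
\[
 \|\chi\,l\,y\|_{L^2L^2}\lesssim e^{-cK/2}+(D+K^{-\delta})K^{-1}.
\]
By Cauchy-Schwarz, $|\Phi_2|\lesssim D+K^{-\delta}$.

Finally,
\[
 |\Phi_3|\lesssim\int_0^T\!\!\int W(|h|^2+|h'|^2)\,dx\,dt,\qquad
 W=|\partial_tv|(|u|+|v|+|l|).
\]
By \eqref{eq-La}, $W$ is $O(\Omega^{11/12})$ in $L^\infty L^{3/2}$ and $O(\Omega)$ in
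$L^\infty L^{12/7}$. Using $L^{5,\infty}\subset L^{24/5}+L^6$ and \eqref{eq-parts}, we get
\[
 |\Phi_3|\lesssim T\,\Omega\,e^{-2cK}+\Omega^{11/12}K^{-2}\lesssim K^{-\delta}.
\]

Altogether, $|\Phi|\lesssim D+K^{-\delta}$. Since $\|v\|_{L^\infty L^4}\lesssim1$,
\eqref{eq-flux} shows that $\|\nabla P_{\le K}u(T)\|_2\lesssim1$. At $t=0$ and $t=T$, the
difference $v-P_{\le K}u$ is then bounded in $L^{9/2}$. It is $O(K^{-1/2})$ in $L^2$ by
\eqref{eq-L2}, and so $O(K^{-\delta})$ in $L^4$. Thus \eqref{eq-flux} becomes
\[
 |E(P_{\le K}u(T))-E(P_{\le K}u_0)|\lesssim D+K^{-\delta}.
\]
The Gagliardo-Nirenberg inequality in \eqref{eq-GN} gives $|E(P_{\le K}u_0)|\lesssim D^2$.
This proves Proposition \ref{prop-energy}. \qed

\section{Concluding the proof}\label{sec-end}

Suppose that $u=S_t\phi$, with $\phi\in H^{1/2}$, has $T_+<\infty$ and
$\sup_{[0,T_+)}\|u\|_\Hc\le M$. Let $\eta$ be as in Proposition \ref{prop-energy}; we are free
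to decrease it in terms of $M$.

\subsection{Choice of scales}

We claim that
\begin{equation}\label{eq-conc}
 \sup_{[0,T_+)}\|P_{>N}u\|_3>\eta\qquad\text{for every }N .
\end{equation}
If not, insert $u=P_{\le N}u+P_{>N}u$ into $F(u)$. The terms with at least two low factors
are bounded in $L^\infty H^{1/2}$, by conservation of mass. To the others we apply the
fractional Leibniz rule in $L^{6/5}$. On each $[0,T']$ with $T'<T_+$, the Strichartz estimates
then give
\[
 \||\nabla|^{1/2}u\|_{L^2L^6}\le C(N,\phi,M,T_+)+C\eta M\||\nabla|^{1/2}u\|_{L^2L^6}.
\]
For small $\eta$, the left side is bounded uniformly in $T'$. Interpolation and Sobolev
embedding give $u\in L^5([0,T_+)\times\R^3)$, contrary to (S1). This proves \eqref{eq-conc}.

For large $n$, let $t_n$ be the first time at which $\|P_{>2^n}u\|_3=\eta$. Since
$u\in C([0,T_+);L^3)$, we have $t_n\to T_+$. Set
\[
 u_n(t,x)=2^{-n}u(4^{-n}t,2^{-n}x),\qquad T_n=4^nt_n\to\infty,\qquad K_n=2n/c .
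\]
For large $n$ we have $T_n\le e^{cK_n}$, and $\|P_{>1}u_n\|_3\le\eta$ on $[0,T_n]$, with
equality at $T_n$.

Let $D_n=\|\min(|\nabla|,K_n)u_n(0)\|_2$ and $R_n=2^nK_n$. Since $R_{n+1}\ge2R_n$,
\[
 \sum_n\frac{D_n^2}{K_n}=\int\sum_n\min\Big(\frac{|\xi|}{R_n},\frac{R_n}{|\xi|}\Big)
 |\xi|\,|\widehat\phi(\xi)|^2d\xi\lesssim M^2 .
\]
But $\sum1/K_n=\infty$. We may thus pass to a subsequence with $D_n\to0$. By Proposition
\ref{prop-energy},
\begin{equation}\label{eq-final}
 \sup_{[0,T_n]}\|P_{\le K_n}u_n\|_\cH\lesssim1,\qquad E\big(P_{\le K_n}u_n(T_n)\big)\to0 .
\end{equation}

\subsection{The limiting solution}

Apply the refined Sobolev inequality \cite{GMO}
\[
 \|h\|_3^3\lesssim\|h\|_\Hc^2\,\sup_NN^{-1}\|P_Nh\|_\infty
\]
to $h=P_{>1}u_n(T_n)$. It yields $N_n\ge1$ with $\|P_{N_n}u_n(T_n)\|_\infty\gtrsim N_n$. Since
$\|P_{>1}u_n(0)\|_\Hc\to0$, the bound \eqref{eq-nojump} shows that $N_n$ is bounded.
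Bernstein's inequality then gives $\|P_{\le K_n}u_n(T_n)\|_4\gtrsim1$.

By \eqref{eq-final} and Lemma \ref{lm-extract}, there are points $x_n$ such that, along a
subsequence,
\[
 \overline{P_{\le K_n}u_n(T_n,\cdot+x_n)}\rightharpoonup g\ne0,\qquad E(g)\le0 .
\]
The functions $U_n(t,x)=\overline{u_n(T_n-t,x+x_n)}$ solve \eqref{eq-NLS} on $[0,T_n]$. They
are locally bounded in $L^4_{t,x}$. To see this, write $u_n=w+z$ as in \eqref{eq-split}. The
part of $u_n$ where $|w|\ge|z|$ is bounded in $X$, and the rest is bounded in
$L^\infty L^3\cap L^2L^6\subset L^4L^4$.

By (S5), a subsequence of $U_n$ converges to a distributional solution $U$ on $[0,\infty)$ with
$\|U(t)\|_\Hc\le M$. We have $\|P_{>K_n}U_n(t)\|_2\lesssim K_n^{-1/2}$. Therefore $U(0)=g$, and
$U\in L^\infty_t\cH$ by \eqref{eq-final}. By (S4), $U=S_tg$. Thus $g\in\cA_M$, which
contradicts Proposition \ref{prop-liouville}.

This proves Theorem \ref{thm-blowup}, and with it Theorems \ref{thm-weak} and
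\ref{thm-main}. \qed

\begin{thebibliography}{99}

\bibitem{AT} L. Ambrosio, D. Trevisan,
\emph{Well-posedness of Lagrangian flows and continuity equations in metric measure spaces},
Anal. PDE \textbf{7} (2014).

\bibitem{ALR} Z. Ammari, Q. Liard, C. Rouffort,
\emph{On well-posedness and uniqueness for general hierarchy equations of Gross-Pitaevskii and
Hartree type}, arXiv:1802.09041.

\bibitem{AN} Z. Ammari, F. Nier,
\emph{Mean field limit for bosons and infinite dimensional phase-space analysis},
Ann. Henri Poincar\'e \textbf{9} (2008).

\bibitem{CW} T. Cazenave, F. Weissler,
\emph{The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$},
Nonlinear Anal. \textbf{14} (1990).

\bibitem{CHPS} T. Chen, C. Hainzl, N. Pavlovi\'c, R. Seiringer,
\emph{Unconditional uniqueness for the cubic Gross-Pitaevskii hierarchy via quantum de Finetti},
Comm. Pure Appl. Math. \textbf{68} (2015); arXiv:1307.3168.

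\bibitem{CH} X. Chen, J. Holmer,
\emph{The derivation of the $\mathbb T^3$ energy-critical NLS from quantum many-body dynamics},
Invent. Math. \textbf{217} (2019).

\bibitem{CHS} X. Chen, J. Holmer, S. Shen,
\emph{Uniqueness of global weak solutions for the defocusing energy-critical NLS},
arXiv:2611.14175.

\bibitem{CSZ} X. Chen, S. Shen, Z. Zhang,
\emph{The unconditional uniqueness for the energy-supercritical NLS}, arXiv:2104.06592.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao,
\emph{Almost conservation laws and global rough solutions to a nonlinear Schr\"odinger equation},
Math. Res. Lett. \textbf{9} (2002).

\bibitem{ESY1} L. Erd\H os, B. Schlein, H.-T. Yau,
\emph{Derivation of the cubic non-linear Schr\"odinger equation from quantum dynamics of
many-body systems}, Invent. Math. \textbf{167} (2007).

\bibitem{ESY2} L. Erd\H os, B. Schlein, H.-T. Yau,
\emph{Derivation of the Gross-Pitaevskii equation for the dynamics of Bose-Einstein condensate},
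Ann. of Math. \textbf{172} (2010).

\bibitem{FT} G. Furioli, E. Terraneo,
\emph{Besov spaces and unconditional well-posedness for the nonlinear Schr\"odinger equation in
$\dot H^s(\R^n)$}, Commun. Contemp. Math. \textbf{5} (2003).

\bibitem{GMO} P. G\'erard, Y. Meyer, F. Oru,
\emph{In\'egalit\'es de Sobolev pr\'ecis\'ees},
S\'eminaire \'EDP, \'Ecole Polytechnique, 1996--1997.

\bibitem{HK} T. Hmidi, S. Keraani,
\emph{Blowup theory for the critical nonlinear Schr\"odinger equations revisited},
Int. Math. Res. Not. (2005).

\bibitem{HTX} Y. Hong, K. Taliaferro, Z. Xie,
\emph{Unconditional uniqueness of the cubic Gross-Pitaevskii hierarchy with low regularity},
SIAM J. Math. Anal. \textbf{47} (2015); arXiv:1402.5347.

\bibitem{HM} R. Hudson, G. Moody,
\emph{Locally normal symmetric states and an analogue of de Finetti's theorem},
Z. Wahrsch. Verw. Gebiete \textbf{33} (1976).

\bibitem{Ka} T. Kato,
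\emph{On nonlinear Schr\"odinger equations II. $H^s$-solutions and unconditional well-posedness},
J. Anal. Math. \textbf{67} (1995).

\bibitem{KT} M. Keel, T. Tao,
\emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998).

\bibitem{KeM} C. Kenig, F. Merle,
\emph{Scattering for $\dot H^{1/2}$ bounded solutions to the cubic, defocusing NLS in 3
dimensions}, Trans. Amer. Math. Soc. \textbf{362} (2010).

\bibitem{KPV} C. Kenig, G. Ponce, L. Vega,
\emph{Small solutions to nonlinear Schr\"odinger equations},
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{10} (1993).

\bibitem{KV} R. Killip, M. Vi\c san,
\emph{Nonlinear Schr\"odinger equations at critical regularity},
Clay Math. Proc. \textbf{17} (2013).

\bibitem{KM} S. Klainerman, M. Machedon,
\emph{On the uniqueness of solutions to the Gross-Pitaevskii hierarchy},
Comm. Math. Phys. \textbf{279} (2008).

\bibitem{LNR} M. Lewin, P. T. Nam, N. Rougerie,
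\emph{Derivation of Hartree's theory for generic mean-field Bose systems},
Adv. Math. \textbf{254} (2014).

\bibitem{LZ} Y. Luo, J. Zheng,
\emph{Unconditional uniqueness for the cubic nonlinear Schr\"odinger equation in
$\dot H^{1/2}(\R^3)$}, arXiv:2610.06501.

\bibitem{MR} F. Merle, P. Rapha\"el,
\emph{Blow up of the critical norm for some radial $L^2$ super critical nonlinear
Schr\"odinger equations}, Amer. J. Math. \textbf{130} (2008); arXiv:math/0605378.

\bibitem{Me} Y. Meyer,
\emph{Wavelets, paraproducts, and Navier-Stokes equations},
Current Developments in Mathematics 1996, International Press.

\bibitem{St} E. St\o rmer,
\emph{Symmetric states of infinite tensor products of $C^*$-algebras},
J. Funct. Anal. \textbf{3} (1969).

\bibitem{Y} B. Yang,
\emph{Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation},
arXiv:2611.40675.

\end{thebibliography}

\end{document}
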